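\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tvd}[2]{\|#1-#2\|_{\mathrm{tvd}}}
\newcommand{\Yes}{\mathsf{Yes}}
\newcommand{\No}{\mathsf{No}}
\newcommand{\Dhide}{\mathcal{D}_{\mathsf{hide}}}
\newenvironment{tbox}{\begin{tcolorbox}[colback=white,arc=0pt,boxrule=0.8pt]}{\end{tcolorbox}}

\title{Estimating Maximum Matching Size in Dynamic Graph Streams\\ Takes $\Theta(\log\log n)$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

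\begin{document}
\maketitle

\begin{abstract}
We determine how many passes are needed to estimate the \emph{size} of a maximum matching in a dynamic graph stream. Our main result is that every algorithm with $\Ot(n)$ space needs $\Omega(\log\log n)$ passes to achieve any constant, or even polylogarithmic, approximation. This is optimal. Such a bound was known for algorithms that output the edges of a matching (Assadi, Behnezhad, Konrad, Naidu and Sundaresan, SODA 2025). For estimation, to our knowledge, even two passes had not been ruled out.

More generally, a $p$-pass $\alpha$-approximation in $\kappa n$ bits, $\kappa\ge1$, requires $\alpha\kappa\log n\ge n^{2^{-O(p)}}$. Together with known algorithmic tools, this determines the number of passes up to a constant factor for every space bound $\Ot(\kappa n)$ and every $\alpha$ above an absolute constant. The bound holds for arbitrary algorithms on simple bipartite graphs, even when all insertions precede all deletions.

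The same lower bound holds for vertex cover size. It also implies that estimating matching size with $\Ot(n)$ queries needs $\Omega(\log\log n)$ rounds of adaptivity, addressing a question of Shah (2026).
\end{abstract}

\section{Introduction}\label{sec:intro}

A graph streaming algorithm reads a sequence of edge updates, possibly several times, with a memory much smaller than the graph. Maximum matching is a central problem in this model, and it comes in two forms: one may ask for the edges of a large matching, or only for an estimate of its size. The second task can be much cheaper. Its answer is a single number, so the algorithm may spend all its resources on a few sampled vertices. For the same reason, lower bounds for finding a matching do not transfer to estimation.

In this paper we show that, in streams with deletions and with at least linear space, estimation has the same doubly logarithmic pass barrier as finding. We first review previous work and then state our results.

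\subsection{Models and Previous Work}

An \emph{insertion-only} stream lists the edges of an $n$-vertex graph $G$. A \emph{dynamic} stream may also delete edges inserted earlier, and $G$ consists of the edges that remain. An algorithm is \emph{semi-streaming} if it uses $\Ot(n)$ space. We write $\opt(G)$ for the maximum matching size, and call a number in $[\opt(G)/\alpha,\opt(G)]$ an \emph{$\alpha$-approximation}.

\paragraph{Insertion-only streams.} The greedy algorithm finds a $2$-approximate matching in one pass, and this ratio is optimal for finding a matching in one semi-streaming pass~\cite{AJX26}. For estimation within $1+\eps$, there are sublinear space lower bounds for one pass~\cite{EHLMO15,BS15} and for several passes~\cite{AKSY20,AN21}. Assadi, Khanna and Li~\cite{AKL17} proved a one-pass bound in terms of the density of Ruzsa--Szemer\'edi graphs. Under a hypothesis on that density, semi-streaming algorithms need $\Omega(\log(1/\eps))$ passes~\cite{AS23}. No insertion-only instance can be hard for semi-streaming algorithms once $\alpha\ge2$.

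\paragraph{Dynamic streams.} In one pass, finding an $\alpha$-approximate matching takes $\widetilde\Theta(n^2/\alpha^3)$ space~\cite{AKLY16,DK20}. Estimation is strictly easier: $\Ot(n^2/\alpha^4)$ space suffices, while $\Omega(n/\alpha^2)$ is necessary, and $n^{2-O(\eps)}$ is necessary for $\alpha=1+\eps$~\cite{AKL17}.

With several passes, semi-streaming algorithms can find an $O(1)$-approximate matching~\cite{AGM12}. Assadi, Behnezhad, Konrad, Naidu and Sundaresan~\cite{ABKNS25} proved that the optimal number of passes for this task is $\Theta(\log\log n)$. Theirs is the result closest to ours. Its lower bound concerns algorithms that output edges, so it leaves the following question: \emph{Can a semi-streaming algorithm estimate the matching size in a dynamic stream in a constant number of passes? In general, how do passes, space and approximation trade off?}

\subsection{Our Results}

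For an approximation ratio $\alpha\ge1$ and a space parameter $\kappa\ge1$, put
\[
 B:=\alpha\kappa\log n,\qquad p^\star:=\log\Big(2+\frac{\log n}{\log B}\Big).
\]

\paragraph{Upper bounds.} The following benchmark is a combination of known tools~\cite{ACGMW15,Veldt24}; for constant $\alpha$ and $\kappa=1$ this combination is pointed out in~\cite{ABKNS25}.

\begin{theorem}\label{thm:upper}
There is a constant $\alpha_0$ such that, for $\alpha_0\le\alpha\le n$ and $\kappa\ge1$, the maximum matching size in a dynamic stream can be $\alpha$-approximated with probability $2/3$ in $\Ot(\kappa n)$ space and $O(p^\star)$ passes.
\end{theorem}

\paragraph{Lower bounds.} Our main theorem shows that this number of passes is optimal throughout the range.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all large $n$ and all $p,\alpha,\kappa\ge1$. If a randomized $p$-pass algorithm uses $\kappa n$ bits and $\alpha$-approximates the maximum matching size in dynamic streams with probability $2/3$, then
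\[
 \alpha\kappa\log n\ \ge\ n^{c^p}.
\]
Consequently $p=\Omega(p^\star)$. This holds even if the graph is bipartite, each edge is inserted at most once, and all insertions precede all deletions.
\end{theorem}

Polylogarithmic factors in $\kappa$ change $p^\star$ by only a constant factor, so the two theorems match. In particular, for small constant $\gamma>0$:
\begin{itemize}
\item With $\Ot(n)$ space, every ratio from a constant $1+\eps$ up to $2^{(\log n)^{1-\gamma}}$ takes $\Theta(\log\log n)$ passes. Here the upper bound for ratios below $\alpha_0$ is that of~\cite{ABKNS25}.
\item With $\Ot(n)$ space, an $n^\gamma$-approximation takes $\Theta(\log(1/\gamma))$ passes.
\item With $n^{1+\gamma}$ space, an $O(1)$-approximation takes $\Theta(\log(1/\gamma))$ passes.
\end{itemize}
A matching yields an estimate, so Theorem~\ref{thm:lower} implies the $\Omega(\log\log n)$ bound of~\cite{ABKNS25}. By K\H{o}nig's theorem it also applies to minimum vertex cover size. The proof is self-contained and does not reduce to linear sketches. We do not determine the best value of $c$.

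\paragraph{Adaptivity of query algorithms.} Matching size can be estimated within a constant factor by $\Ot(n)$ adaptive adjacency-list queries~\cite{Beh21}. Shah~\cite{Shah26} proved that one non-adaptive round of $\Ot(n)$ queries cannot do this, and asked what is possible with two or more rounds.

\begin{corollary}\label{cor:query}
An algorithm that $\alpha$-approximates the maximum matching size with probability $2/3$ using $\kappa n$ queries needs $\Omega(p^\star)$ adaptive rounds. The queries may be any mixture of degree queries, adjacency-list queries, and queries for the number of edges in a given set of vertex pairs.
\end{corollary}

The last type includes adjacency-matrix, cut and independent-set queries.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Logarithms are base two. For disjoint sets $L,R$ of $N$ vertices each, we call the elements of $\Omega:=L\times R$ \emph{slots}. We identify a set of slots with its indicator vector. In lower bounds we charge a streaming algorithm only for the state it keeps between updates; its random bits are free.

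\paragraph{Total Variation Distance.} We write $\tvd{\mu}{\nu}=\frac12\sum_z|\mu(z)-\nu(z)|$. This distance is jointly convex and cannot increase when the same randomized map is applied to both distributions. If the density of $\nu$ with respect to $\mu$ has variance $\sigma^2$ under $\mu$, then $\tvd{\mu}{\nu}\le\sigma/2$. We use two consequences.

\begin{claim}\label{clm:bit}
Let $U$ be a uniformly random subset of $\Omega$. Perform $j$ independent operations, each of which picks a uniform slot from a fixed set of at least $N/2$ slots and sets its bit to a fixed value. The result is within distance $j/\sqrt N$ of uniform.
\end{claim}
\begin{proof}
After one operation, the density is twice the fraction of the eligible bits that have the prescribed value. Its variance is at most $2/N$. Now use the triangle inequality.
\end{proof}

\begin{claim}\label{clm:poisson}
Take a multiset of $\mathrm{Poisson}(\lambda)$ independent samples from a finitely supported distribution $\mu$. Adding one independent sample with density $g$ with respect to $\mu$ changes the distribution of the multiset by at most $\frac12\sqrt{\Ex_\mu[g^2]/\lambda}$.
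\end{claim}
\begin{proof}
The multiplicities $n_z$ are independent Poisson variables with means $\lambda\mu(z)$. Adding a copy of $z$ gives density $n_z/(\lambda\mu(z))$. So the new multiset has density $\sum_z n_zg(z)/\lambda$, whose variance is $\Ex_\mu[g^2]/\lambda$.
\end{proof}

\subsection{Tools from Information Theory}

\begin{fact}\label{fact:info}
Let $\xi_1,\dots,\xi_j$ be independent bits, each equal to $1$ with probability $q\in(0,1/2]$, and let $Q$ be independent of them. Let $S_i$ be a function of $Q$ for each $i$, and let $\Pi$ be a random string of $s$ bits. Let $\psi_i$ be the distance between the distributions of $\Pi$ given $(S_i,\xi_i=0)$ and given $(S_i,\xi_i=1)$. Then $\sum_i\Ex[\psi_i^2]\le 2s/q$.
\end{fact}
\begin{proof}
By independence and the chain rule,
\[
 \sum_i I(\xi_i;\Pi\mid S_i)\le\sum_i I(\xi_i;\Pi\mid Q)\le I(\xi_1,\dots,\xi_j;\Pi\mid Q)\le s.
\]
Fix $S_i$. Let $\mu_0,\mu_1$ be the two distributions and $\mu=(1-q)\mu_0+q\mu_1$. By Pinsker's inequality, the mutual information is at least $q\,\mathrm{KL}(\mu_1\|\mu)\ge2q(1-q)^2\psi_i^2\ge q\psi_i^2/2$.
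\end{proof}

\subsection{Communication Protocols and an XOR Lemma}

In a \emph{$k$-message protocol}, Alice and Bob alternately send messages of fixed lengths, starting with Alice. They may use private coins. The protocol is defined on all input pairs, and its \emph{cost} is the total length of the messages.

We also need to run $m$ independent instances together. Instance $i$ consists of a uniform bit $b_i$ and a pair of inputs $(X_i,Y_i)$, whose distribution depends on $b_i$. Each instance has its own Alice and Bob. The $2m$ players write $s$-bit messages on a common board in a fixed order, in which each pair alternates for $r$ messages, starting with its Alice. A message is a function of the writer's input and the board.

The next lemma is in the spirit of the streaming XOR lemma of~\cite{AN21}. We prove it by the potential argument used for decision trees in~\cite{NRS99,Sha03}.

\begin{lemma}\label{lem:xor}
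Suppose that, for each $i$, every deterministic protocol on $(X_i,Y_i)$ with $r$ messages of $s$ bits has transcript distributions at distance at most $\eps$ under $b_i=0$ and $b_i=1$. Then for every function $f\in[-1,1]$ of the final board and every $I\subseteq[m]$,
\[
 \Big|\Ex\Big[f\cdot\prod_{i\in I}(-1)^{b_i}\Big]\Big|\le\eps^{|I|}.
\]
\end{lemma}
\begin{proof}
At any time, the inputs consistent with the board form a product of rectangles $Q_1,\dots,Q_m$, one per instance. So the instances remain independent given the board. For a rectangle $Q$ of positive probability, define
\[
 V_i(Q,r):=\big|\Ex[(-1)^{b_i}\mid Q]\big|,\qquad V_i(Q,j):=\max\ \Ex\big[V_i(Q',j+1)\mid Q\big]\quad(j<r).
\]
The maximum is over all $s$-bit functions of the input of the sender of message $j+1$, and $Q'$ is the subrectangle determined by the value of the function. Initially $V_i$ is the largest expected absolute bias of $b_i$ given the transcript of a protocol. For each protocol this bias equals the distance in the hypothesis, so initially $V_i\le\eps$.

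Let $j_i$ be the number of messages written so far by pair $i$. A new message changes at most one factor of $\prod_{i\in I}V_i(Q_i,j_i)$, and by the definition of $V_i$ it does not increase that factor in expectation. Hence the final product has expectation at most $\eps^{|I|}$. By independence, the final product is the absolute value of the conditional expectation of $\prod_{i\in I}(-1)^{b_i}$ given the board.
\end{proof}

\section{Technical Overview}\label{sec:overview}

\subsection{Lower Bounds}

Alice inserts a dense random graph and Bob deletes almost all of it. What remains is a graph with a very small vertex cover, together with some planted edges. We want the planted edges to be invisible, even at a vertex on which the algorithm concentrates. There are three steps.

\paragraph{Hiding an edge at a random location.} For each message, its sender's input is perturbed by one level of \emph{noise}: random edges that touch a small random set of vertices. Earlier messages have denser noise. There are so many noise edges inside this set that the message depends very little on a typical one. We would like to conclude the same for a random edge $e$ outside the set.

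The difference between the two cases is a pair of stars at the endpoints of $e$. We can add the stars to \emph{both} inputs at almost no cost, since they vanish in the dense random graph. We then remove them from the \emph{receiver's} input. This can matter only through earlier messages, which by induction do not notice it.

The insert-then-delete instances, and the idea of comparing an edge with edges between covered vertices, go back to Dark and Konrad~\cite{DK20}. One level per message is used in~\cite{ABKNS25}. Our induction is on the sensitivity of the transcript to an edge of a randomly embedded forest. It needs no direct sum or message compression, and it applies to edges at the end of a path from a known vertex.

\paragraph{Hiding an edge at a known vertex.} All edges at a known vertex $u$ can be read, so here we must hide what an edge means. We add \emph{padding}, which consists of random stars of increasing sizes. An extra edge $(u,z)$ would look like padding if $z$ had a star. To expose the edge, the players must therefore detect missing edges at $z$. Repeating this argument moves the question one step from $u$ at each level, until the first step applies. Related uses of a few high-degree vertices appear in~\cite{PR07,KMW16,KMNT20}.

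\paragraph{From one edge to the matching size.} An algorithm may combine weak evidence from all vertices, so we need advantage well below $1/n$ per vertex. We take $m$ independent copies of the construction with a common left side. Each left vertex has $m$ bits that say in which copies it has a planted edge. In the $\Yes$ case some bit is $1$, in the $\No$ case usually none is, and any $\Theta(\log n)$ of the bits have the same distribution in both cases. Only long parities can then distinguish the cases, and Lemma~\ref{lem:xor} makes them useless. Moment matching of this kind is standard in estimating support size~\cite{RRSS09}, and a hybrid argument followed by an XOR lemma is used in~\cite{AN21}.

\subsection{Upper Bounds}

We contract the graph at random to $O(n/\alpha)$ vertices and compute a random greedy independent set. Each phase reduces the remaining degree roughly to its square root, and we stop when the remaining graph fits in memory.

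\section{A Communication Lower Bound for Detecting an Edge}\label{sec:hide}

\begin{theorem}\label{thm:hide}
There is a constant $c_0\ge1$ such that the following holds for all integers $r\ge1$, $\Lambda\ge c_08^r$ and $N\ge\Lambda^{2\cdot12^{2r}}$. There is a distribution $\Dhide$ on pairs $Y_0\subseteq X_0\subseteq\Omega$ with these properties.
\begin{enumerate}
\item $\Ex[\opt(X_0\setminus Y_0)]\le N/\Lambda$.
\item Fix any $u\in L$, and let $e=(u,z)$ for an independent uniform $z\in R$. For every $r$-message protocol of cost at most $\Lambda N$, the transcript distributions on $(X_0,Y_0)$ and on $(X_0\cup\{e\},Y_0\setminus\{e\})$ are at distance at most $1/\Lambda$.
\end{enumerate}
\end{theorem}

\begin{tbox}
\textbf{The distribution $\Dhide$.}

\smallskip
\textbf{Parameters:} $t_i:=\Lambda^{12^i}$ for $0\le i\le2r$, and $w_k:=t_{2r-k}$ for $0\le k\le r$. All choices below are independent.
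\begin{enumerate}
\item \textbf{Mask.} Let $U$ be a uniformly random subset of $\Omega$.
\item \textbf{Noise.} For $k\in[r]$, put each vertex in $C_k$ with probability $w_k^{-2}$. Put each slot that has an endpoint in $C_k$ into $Z_k$ with probability $w_k^9/N$.
\item \textbf{Padding.} For each level $d\in\{0,\dots,r-1\}$ and each side, draw $\mathrm{Poisson}(N/\Lambda^2)$ stars. A star has a uniform center on that side and a sequence of $t_d^6$ independent uniform leaves on the other side. Let $W$ be the set of slots used by these stars.
\item Set
\[
 X_0:=U\cup W\cup\bigcup_{k\text{ odd}}Z_k,\qquad Y_0:=U\setminus\Big(W\cup\bigcup_{k\text{ even}}Z_k\Big).
\]
\end{enumerate}
\end{tbox}

The star centers and the sets $C_k$ cover $X_0\setminus Y_0$. Their expected total size is at most $4rN/\Lambda^2\le N/\Lambda$, which proves Part~1. We now fix $u$ and prove Part~2. Note that $w_{k-1}=w_k^{12}$ and $N\ge w_k^{24}$ for $k\in[r]$.

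\subsection{Edges Far From the Root}\label{sec:noise}

\begin{definition}[Template]
A \emph{template} $T$ is a forest whose vertices are assigned to the two sides, with every edge joining different sides. One left vertex is the \emph{root}. Every other vertex $v$ has a set $A_v$ of at least $N/2$ possible locations on its side. The edges are ordered, and each has a \emph{label} in $\{0,1\}^2$, consisting of a bit for Alice and a bit for Bob.

A vertex is \emph{inner} if it is the root or has degree at least two. An edge is \emph{$k$-far} if both endpoints are at distance at least $k$ from the root. Edges outside the root's component are $k$-far for all $k$.
\end{definition}

A template generates a pair $(x,y)$ of subsets of $\Omega$ as follows. Place the root at $u$, and place every other vertex $v$ independently and uniformly in $A_v$. Start from $x=y=U$ for a uniform set $U$. Then, in order, overwrite the two bits at the slot of each edge by its label. We do not require $y\subseteq x$.

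A \emph{collision} occurs if two non-isolated vertices get the same location. For a template with $j$ edges this has probability at most $4j^2/N$. Without a collision, the order of the edges is irrelevant.

For a $k$-message protocol, let $\Pi(x,y)$ be the distribution of its transcript on the inputs
\[
 x\cup\bigcup_{j\le k,\ j\text{ odd}}Z_j\qquad\text{and}\qquad y\setminus\bigcup_{j\le k,\ j\text{ even}}Z_j .
\]
Here $x$ and $y$ are fixed, and the randomness comes from the noise and the private coins. Write
\[
 D(x,y;x',y'):=\tvd{\Pi(x,y)}{\Pi(x',y')}.
\]
Suppose $T'$ is obtained from $T$ by flipping one bit of one label. The \emph{sensitivity} of this flip is $\Ex[D(x,y;x',y')]$, where $(x,y)$ and $(x',y')$ are generated by $T$ and $T'$ from the same $U$ and the same locations.

\begin{lemma}\label{lem:far}
Let $0\le k\le r$, and consider any $k$-message protocol of cost at most $\Lambda N$. Let $T$ have at most $w_k$ edges and at most $3r+1-2k$ inner vertices. Then flipping either bit of a $k$-far edge has sensitivity at most $1/w_k$.
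\end{lemma}

We prove the lemma by induction on $k$. For $k=0$ the transcript is empty. Let $k\ge1$ and put
\[
 w:=w_k,\qquad \delta:=w^{-2},\qquad \Delta:=w^9,\qquad q:=\Delta/N .
\]
Assume that Alice sends message $k$. If Bob does, the same proof applies after exchanging the two players and the bit values $0$ and $1$. Throughout, $O(\cdot)$ hides only absolute constants. For a vertex set $C$, let $D_C$ be defined like $D$, but with $C_k$ fixed to $C$.

\begin{claim}\label{clm:bob}
In a template with at most $w^{12}$ edges and at most $3r+3-2k$ inner vertices, flipping Bob's bit on a $(k-1)$-far edge has sensitivity at most $w^{-12}$. This holds for $D$ and for every $D_C$.
\end{claim}
\begin{proof}
Regard each player's noise as private coins. Given the first $k-1$ messages, the distribution of Alice's coins, and hence of message $k$, depends on $x$ but not on $y$. So when only $y$ changes, the distance between the transcripts equals the distance between their first $k-1$ messages. These messages form a $(k-1)$-message protocol in which Alice privately adds $Z_k$ to her input, with $C_k$ either random or fixed. Apply the induction hypothesis to that protocol.
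\end{proof}

This proves the lemma for Bob's bit. Now consider flipping Alice's bit on a $k$-far edge $e=(a,b)$. We use $a,b,e$ for their locations as well. Let $T_0$ be $T$ without $a$, $b$ and their edges. For $V\subseteq\Omega$, let $(x(V),y(V))$ be the result of overwriting $(V,V)$ by the edges of $T_0$. Define
\[
 \varphi(V,e):=D\big(x(V),y(V);\ x(V)\cup\{e\},y(V)\big),\qquad \Phi:=\Ex[\varphi(U,e)].
\]
In $\Phi$, the set $U$ and the slot $e$ are uniform, and they are independent of each other and of the locations of $T_0$. The next claim detaches $e$ from the rest of the template.

\begin{claim}\label{clm:detach}
The sensitivity of flipping Alice's bit on $e$ is at most $4\cdot8^r\,\Phi+O(w^{-2})$.
\end{claim}
\begin{proof}
Let $F$ be the set of edges other than $e$ that touch $a$ or $b$. They are all $(k-1)$-far. In both $T$ and $T'$, change Bob's bit to equal Alice's on every edge of $F$, and change it to $0$ on $e$. By Claim~\ref{clm:bob} and the triangle inequality, this changes the sensitivity by at most $2w\cdot w^{-12}$.

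Let $F_1$ consist of the edges of $F$ whose other endpoint is not inner, and let $F_2=F\setminus F_1$. The other endpoints are distinct, so $|F_2|\le3r-1$. Obtain $V$ from $U$ by writing Alice's bits on $F_1$, then on $F_2$, and then writing $0$ on $e$. Unless there is a collision, the distance we must bound is now $\varphi(V,e)$.

Condition on all locations except those of the leaves attached by $F_1$. These leaves are isolated in $T_0$, so the function $\varphi(\cdot,e)$ is fixed. By Claim~\ref{clm:bit}, writing the bits of $F_1$ leaves $U$ within distance $w/\sqrt N$ of uniform. Overwriting at most $3r$ fixed slots of a uniform set gives a distribution with density at most $8^r$. Thus the conditional expectation of $\varphi(V,e)$ is at most $w/\sqrt N+8^r\,\Ex_U[\varphi(U,e)]$.

Since $k\ge1$, neither $a$ nor $b$ is the root. So $e$ is independent of the locations of $T_0$, and it has density at most $4$ with respect to a uniform slot. Averaging proves the claim.
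\end{proof}

Next we attach stars to $e$, so that it looks like a noise edge to Alice. Let $U$, $e=(a,b)$ and the locations of $T_0$ be as in the definition of $\Phi$, and write $x=x(U)$ and $y=y(U)$. Independently draw $C$ with the distribution of $C_k$, and put each vertex outside $C$ into a set $P$ with probability $q$. Let $S$ consist of the slots other than $e$ that join $a$ or $b$ to a vertex of $P$. Define
\[
 \psi:=D_C\big(x\cup S,\,y;\ x\cup S\cup\{e\},\,y\big).
\]

\begin{claim}\label{clm:stars}
$\Phi\le\Ex[\psi]+O(w^{-2})$.
\end{claim}
\begin{proof}
Define $\varphi_C$ like $\varphi$, using $D_C$. By convexity, $\Phi\le\Ex[\varphi_C(U,e)]$. By the inequalities of Markov and Chebyshev, we have $|C|\le N/2$ and $|P|\le4\Delta$ except with probability $O(\delta+1/\Delta)$. Fix such a set $C$ and such values of $|P\cap L|$ and $|P\cap R|$.

Form a template $T_1$ by adding one component to $T_0$. It consists of the edge $e=(a,b)$, with $A_a=L$ and $A_b=R$, together with $|P\cap R|$ leaves at $a$ placed in $R\setminus C$, and $|P\cap L|$ leaves at $b$ placed in $L\setminus C$. We couple the new leaves with $P$ so that their edges occupy exactly $S$ unless $T_1$ has a collision. A collision has probability $O(w^{18}/N)=O(w^{-6})$.

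By Claim~\ref{clm:bit}, adding the new leaf edges to $U$ changes its distribution, given $e$ and the locations of $T_0$, by at most $4\Delta/\sqrt N\le4w^{-3}$. Hence
\[
 \Ex[\varphi_C(U,e)]\le\Ex[\varphi_C(U\cup S,e)]+O(w^{-3}).
\]
Without a collision,
\[
 \varphi_C(U\cup S,e)=D_C\big(x\cup S,\,y\cup S;\ x\cup S\cup\{e\},\,y\cup S\big).
\]
This differs from $\psi$ only in Bob's bits on $S$.

To compare the two, generate $U$ from a uniform set by overwriting the slot of each new edge $f$, including $e$, with an independent uniform bit $\beta_f$. This keeps $U$ uniform and independent of the locations. Condition on the bits $\beta_f$. Barring a collision, all four input pairs in the two distances are generated by $T_1$: the label of $e$ is $(\beta_e,\beta_e)$ or $(1,\beta_e)$, and the new leaf edges have labels $(1,1)$ for $\varphi_C$ and $(1,\beta_f)$ for $\psi$.

The template $T_1$ has at most $w+4\Delta\le w^{12}$ edges and at most two more inner vertices than $T$. Its new edges lie outside the root's component. We may therefore apply Claim~\ref{clm:bob} to each of the at most $8\Delta$ flips, at a total cost of $8\Delta w^{-12}=8w^{-3}$.
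\end{proof}

\begin{claim}\label{clm:info}
$\Ex[\psi]=O(w^{-2})$.
\end{claim}
\begin{proof}
Fix $x$ and $y$; they are independent of $(C,e,S)$. For a vertex set $C'$, consider the experiment that defines $\Pi(x,y)$, with $C_k=C'$. For each slot $e=(a,b)$ with both endpoints in $C'$, the set $Z_k$ splits into three independent parts:
\begin{itemize}
\item its slots that touch $C'\setminus\{a,b\}$;
\item the set $S_e$ of its slots that join $a$ or $b$ to a vertex outside $C'$;
\item the slot $e$ itself, whose presence we denote by the bit $\xi_e$.
\end{itemize}
Given $S_e$, the distance between the transcripts under $\xi_e=0$ and $\xi_e=1$ is thus
\[
 \psi_{C',e}:=D_{C'\setminus\{a,b\}}\big(x\cup S_e,\,y;\ x\cup S_e\cup\{e\},\,y\big).
\]
Apply Fact~\ref{fact:info}, with $Q$ the set of slots of $Z_k$ that have exactly one endpoint in $C'$. It gives $\sum_e\Ex[\psi_{C',e}^2]\le2\Lambda N/q$.

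Now return to the experiment that defines $\psi$. The probability that it picks a given slot $e=(a,b)$ inside $C'$ and the set $C=C'\setminus\{a,b\}$ is
\[
 \frac{1}{N^2}\cdot\frac{(1-\delta)^2}{\delta^2}\cdot\Pr(C_k=C').
\]
Given this outcome, $\psi$ is distributed as $\psi_{C',e}$. Summing over $C'$ and $e$,
\[
 \Ex\big[\psi^2\cdot\mathbf 1(a,b\notin C)\big]\le\frac{1}{\delta^2N^2}\cdot\frac{2\Lambda N}{q}=\frac{2\Lambda}{\delta^2\Delta}\le2w^{-4},
\]
because $\Lambda\le w$. The probability that $a$ or $b$ lies in $C$ is at most $2\delta$. The claim follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Claim~\ref{clm:bob} handles Bob's bit. By Claims~\ref{clm:detach}--\ref{clm:info}, Alice's bit has sensitivity $O(8^rw^{-2})$. Since $w\ge\Lambda\ge c_08^r$, this is at most $1/w$ when $c_0$ is large enough.
\end{proof}

\subsection{Edges at the Root}\label{sec:padding}

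Fix an $r$-message protocol of cost at most $\Lambda N$. In this subsection every template is a tree, every set $A_v$ is an entire side, and every label is $(1,0)$. Let $E_T$ be the random set of slots occupied by $T$. Let $\Pi[T]$ be the distribution of the transcript on $(X_0\cup E_T,\,Y_0\setminus E_T)$, over all the randomness, including the locations.

\begin{lemma}\label{lem:near}
Let $0\le d\le r$. Let $T$ have at most $t_d$ edges and at most $d+1$ inner vertices. Let $e$ join a vertex $v$ at depth $d$ to a leaf $v'$ at depth $d+1$. Then
\[
 \tvd{\Pi[T]}{\Pi[T-e]}\le1/t_d .
\]
\end{lemma}
\begin{proof}
We use downward induction on $d$.

Suppose $d=r$. Condition on the padding $W$, and regard adding $W$ to Alice's input and removing it from Bob's as part of the protocol. Put $e$ first in the order of the edges. Omitting $e$ is then equivalent in distribution to labelling it $(\beta,\beta)$ for a uniform bit $\beta$. Both possible labels differ from $(1,0)$ in one bit. The edge $e$ is $r$-far and $t_r=w_r$, so Lemma~\ref{lem:far} and convexity give the bound.

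Suppose $d<r$, and put $J=t_d^6$. Obtain $T^+$ by attaching $J-1$ new leaves to $v'$. Condition on the locations of the vertices of $T$ other than $v'$. The edges of $T^+$ at $v'$ form a star with a uniform center, one leaf at $v$, and $J-1$ uniform leaves. List $v$ at a uniformly random position among the leaves.

With respect to a padding star of level $d$ centered on the same side, this star has density $g=(N/J)\,\#_v$, where $\#_v$ is the number of leaves located at $v$. For a padding star, $\#_v$ is binomial with parameters $J$ and $1/N$. So $\Ex[\#_v^2]\le2J/N$ and $\Ex[g^2]\le2N/J$. The inputs treat padding edges and template edges in the same way. Claim~\ref{clm:poisson}, with $\lambda=N/\Lambda^2$, therefore gives
\[
 \tvd{\Pi[T^+]}{\Pi[T-e]}\le\Lambda/\sqrt J\le t_d^{-2}.
\]
Now remove the new leaves of $T^+$ one at a time. Each intermediate tree has at most $t_d+J\le t_{d+1}$ edges and at most $d+2$ inner vertices, and $v'$ has depth $d+1$. By induction,
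\[
 \tvd{\Pi[T^+]}{\Pi[T]}\le J/t_{d+1}=t_d^{-6}.
\]
The two bounds add up to at most $1/t_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hide}]
Part~1 was shown above. Part~2 is Lemma~\ref{lem:near} for $d=0$ and the tree with a single edge.
\end{proof}

\section{Pass Lower Bounds for $\alpha$-Approximating Matching Size}\label{sec:lower}

We now derive Theorem~\ref{thm:lower} from Theorem~\ref{thm:hide}.

\subsection{A Hard Input Distribution}

We need two distributions that agree on small sets of coordinates but are separated by the OR function. Their existence is known from the approximate degree of OR; see~\cite{Spa08,BIVW16}. We include a proof, which uses quadratically spaced points as in~\cite{Spa08}.

\begin{lemma}\label{lem:moments}
Let $\ell\ge1$ and $g\ge2$ be integers, and let $m=g\ell^2$. There are distributions $\nu_\Yes,\nu_\No$ on $\{0,1\}^m$ with the same marginal on every set of $\ell$ coordinates, such that a sample of $\nu_\Yes$ is always nonzero and a sample of $\nu_\No$ is nonzero with probability at most $4/g$.
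\end{lemma}
\begin{proof}
Let $h_i=gi^2$ for $0\le i\le\ell$. By Lagrange interpolation, every polynomial $f$ of degree at most $\ell$ satisfies
\[
 f(1)=\sum_{i=0}^{\ell}\lambda_if(h_i),\qquad\lambda_i=\prod_{j\ne i}\frac{1-h_j}{h_i-h_j}.
\]
We have $\lambda_0>0$. For $i\ge1$,
\[
 |\lambda_i|\le\frac1{gi^2}\prod_{j\in[\ell]\setminus\{i\}}\frac{j^2}{|j^2-i^2|}
 =\frac1{gi^2}\cdot\frac{2(\ell!)^2}{(\ell-i)!\,(\ell+i)!}\le\frac2{gi^2}.
\]
Hence $\sum_{i\ge1}|\lambda_i|\le4/g$.

Define two measures on $\{0,\dots,m\}$. The first has mass $1$ at $1$, and mass $-\lambda_i$ at each $h_i$ with $\lambda_i<0$. The second has mass $\lambda_i$ at each $h_i$ with $\lambda_i>0$. Their moments agree up to order $\ell$. In particular they have the same total mass, which is at least $1$. To sample $\nu_\Yes$ or $\nu_\No$, draw a weight from the first or second normalized measure, and then draw a uniform string of that weight. The probability of any pattern on $\ell$ given coordinates is a polynomial of degree at most $\ell$ in the weight, so the marginals agree.
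\end{proof}

\begin{tbox}
\textbf{The hard distributions $\mathcal D_\theta$, for $\theta\in\{\Yes,\No\}$.}

\smallskip
\textbf{Parameters:} $r=2p$, \ $g=10^4\lceil\alpha\rceil$, \ $\ell=\lceil\log n\rceil+4$, \ $m=g\ell^2$, \ $\Lambda=\lceil B\rceil^{3p}$, and $N=20\lfloor n/(20(m+1))\rfloor$.
\begin{enumerate}
\item Take disjoint vertex sets $L,R_1,\dots,R_m$ of size $N$. All other vertices are isolated.
\item For each $i\in[m]$, independently draw $(X_0^i,Y_0^i)\sim\Dhide$ on $L\times R_i$.
\item For each $u\in L$, independently draw $b_u\sim\nu_\theta$ and uniform vertices $z_{u,i}\in R_i$ for $i\in[m]$. Let $H_i:=\{(u,z_{u,i}):b_u(i)=1\}$.
\item Let $X_i:=X_0^i\cup H_i$ and $Y_i:=Y_0^i\setminus H_i$. The stream inserts $X_1,\dots,X_m$ and then deletes $Y_1,\dots,Y_m$.
\end{enumerate}
\end{tbox}

Assume that $B<n^{c^p}$, where $c$ is a small enough constant, and that $n$ is large. Since $B\ge\log n$ and $m=O(\alpha\log^2n)$, we have
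\[
 \Lambda\ge\max\{c_08^r,\ gm,\ 2r(m+1)\kappa\}.
\]
Moreover $40(m+1)\Lambda^{2\cdot12^{2r}}\le B^{2^{O(p)}}\le n$, by the choice of $c$. Thus $N\ge n/(2(m+1))$, the hypotheses of Theorem~\ref{thm:hide} hold, and
\begin{equation}\label{eq:cost}
 r\cdot\kappa n\le\Lambda N.
\end{equation}
The sets $X_i$ are disjoint and $Y_i\subseteq X_i$, so the stream has the form required in Theorem~\ref{thm:lower}. Its final graph is $G=\bigcup_i\big(H_i\cup(X_0^i\setminus Y_0^i)\big)$.

\begin{claim}\label{clm:gap}
Under $\mathcal D_\Yes$, $\opt(G)\ge N/40$ with probability at least $0.95$. Under $\mathcal D_\No$, $\opt(G)<N/(40\alpha)$ with probability at least $0.98$.
\end{claim}
\begin{proof}
Under $\mathcal D_\Yes$, take $N/20$ fixed vertices $u\in L$. For each, choose the edge $(u,z_{u,i})$ with the smallest $i$ such that $b_u(i)=1$. Two chosen edges share an endpoint with probability at most $1/N$, so the expected number of such pairs is at most $N/800$. With probability at least $0.95$ there are at most $N/40$ pairs. Discarding one edge from each pair leaves a matching of size at least $N/40$.

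Under $\mathcal D_\No$, the vertices $u$ with $b_u\ne0$ cover all the sets $H_i$. By Lemma~\ref{lem:moments} and Theorem~\ref{thm:hide},
\[
 \Ex[\opt(G)]\le\frac{4N}{g}+\frac{mN}{\Lambda}\le\frac{5N}{g}\le\frac{N}{2000\alpha}.
\]
Apply Markov's inequality.
\end{proof}

\subsection{The Reduction From Detecting an Edge}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose the algorithm exists and $B<n^{c^p}$. Say that it \emph{accepts} if its estimate is at least $N/(40\alpha)$. By Claim~\ref{clm:gap}, its acceptance probabilities under $\mathcal D_\Yes$ and $\mathcal D_\No$ differ by at least $1/3-0.07>1/4$.

Change the distribution of $b_u$ from $\nu_\No$ to $\nu_\Yes$ for one vertex at a time. For some $u$, this changes the acceptance probability by at least $1/(4N)$. By averaging, we can fix the algorithm's random bits, and all $b_{u'}$ and $z_{u',i}$ with $u'\ne u$, so that this remains true. Let $F(b)$ be the resulting acceptance probability when $b_u=b$. Then
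\begin{equation}\label{eq:hybrid}
 \big|\Ex_{\nu_\Yes}[F]-\Ex_{\nu_\No}[F]\big|\ge\frac1{4N}.
\end{equation}

Write $F=\sum_{I\subseteq[m]}\widehat F(I)\chi_I$, where $\chi_I(b)=\prod_{i\in I}(-1)^{b(i)}$. To bound $\widehat F(I)$, let $b_u$ be uniform. The $m$ triples $(b_u(i),X_i,Y_i)$ are then independent. Give $X_i$ and $Y_i$ to the $i$-th pair of players in Lemma~\ref{lem:xor}. The players run the algorithm, each writing its memory state on the board after processing their part of the stream. Over $p$ passes, each pair alternately writes $r=2p$ messages of at most $\kappa n$ bits.

Up to adding a fixed set of slots to $X_i$ and removing it from $Y_i$, which the players can do themselves, the cases $b_u(i)=0$ and $b_u(i)=1$ are the two cases of Theorem~\ref{thm:hide}. By~\eqref{eq:cost}, the hypothesis of Lemma~\ref{lem:xor} holds with $\eps=1/\Lambda$. Therefore $|\widehat F(I)|\le\Lambda^{-|I|}$.

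The characters with $|I|\le\ell$ have equal expectations under $\nu_\Yes$ and $\nu_\No$. Since $\Lambda\ge2m$, the left side of~\eqref{eq:hybrid} is at most
\[
 2\sum_{j>\ell}\binom mj\Lambda^{-j}\le2\sum_{j>\ell}2^{-j}=2^{1-\ell}\le\frac1{8n}.
\]
This contradicts~\eqref{eq:hybrid}. Hence $B\ge n^{c^p}$. Taking logarithms twice and using $p\ge1$ gives $p=\Omega(p^\star)$.
\end{proof}

\subsection{Query Algorithms}

\begin{proof}[Proof of Corollary~\ref{cor:query}]
Raise the success probability to $0.9$ by taking the median of a constant number of parallel runs. We simulate each round in one pass. We store all answers so far; together with the random bits, they determine the next round's queries. A degree or edge-count query needs one counter.

For adjacency-list queries, we give each list a uniformly random order and reveal it lazily. If a round asks for $j$ new positions in the list of $v$, we need the degree of $v$ and a uniformly random sequence of $j$ distinct unrevealed neighbors, or all of them if there are fewer. To obtain it, subsample the possible unrevealed neighbors at rates $1,\frac12,\frac14,\dots$, and apply sparse recovery with sparsity $O(j+\log n)$ at each rate. With high probability, the highest rate at which recovery succeeds gives enough neighbors. By symmetry, a random sequence drawn from them has the required distribution.

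The simulation uses $\Ot(\kappa n)$ space and fails with probability $o(1)$. Now apply Theorem~\ref{thm:lower}.
\end{proof}

\section{Pass Upper Bounds for $\alpha$-Approximating Matching Size}\label{sec:upper}

The \emph{random greedy} algorithm scans the vertices in a uniformly random order. It adds each vertex that is still present to an independent set, and removes that vertex and its neighbors. We use two known properties for a graph on $n'\le n$ vertices.

\begin{lemma}[\cite{Veldt24}]\label{lem:veldt}
The complement of the random greedy independent set is a vertex cover whose expected size is at most twice the minimum.
\end{lemma}

\begin{lemma}[\cite{ACGMW15}]\label{lem:residual}
With probability $1-1/\mathrm{poly}(n)$, after the first $t$ vertices have been scanned, the remaining graph has maximum degree $O((n'/t)\log n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
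Let $\alpha_0=8000$, $\beta=\alpha/\alpha_0$ and $n'=\max\{100,\lceil n/\beta\rceil\}$. Assign the vertices independently and uniformly to $n'$ groups. Contract the groups and discard loops, obtaining $G'$. Clearly $\opt(G')\le\opt(G)$.

Fix a matching of $G$ with $j=\min\{\opt(G),\lfloor n'/100\rfloor\}\ge\opt(G)/(100\beta)$ edges. For each of them, the probability that one of its endpoints shares a group with another of the $2j$ endpoints is at most $4j/n'\le0.04$. So with probability at least $0.92$ we have $\opt(G')\ge j/2\ge\opt(G)/(200\beta)$.

Let $A$ be the complement of the random greedy independent set of $G'$. By Lemma~\ref{lem:veldt} and Markov's inequality, $\opt(G')\le|A|\le40\,\opt(G')$ with probability at least $0.9$. When both events hold, $|A|/40$ is an $\alpha$-approximation.

We compute $A$ in phases, as in~\cite{ACGMW15}. A phase begins with a parameter $d$ such that the remaining degree is $O(d\log n)$; initially $d=n'$. It scans the order up to position $\lceil n'/\sqrt d\rceil$. Each remaining edge has both endpoints in the newly scanned part with probability $O(1/d)$, so this part spans $O(n'\log n)$ edges in expectation. One pass of sparse recovery finds them in $\Ot(n')$ space, except with probability $O(1/\log n)$. A second pass, with one counter per vertex, finds the neighbors of the chosen vertices. By Lemma~\ref{lem:residual}, the next phase may use $\sqrt d$ in place of $d$.

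Once $d\le\beta\kappa\log n$, we recover the entire remaining graph in $\Ot(n'\beta\kappa)=\Ot(\kappa n)$ space and finish in memory. This happens after $O(p^\star)$ phases. The total failure probability is at most $0.18+o(1)$.
\end{proof}

\end{document}
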